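\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\z}{\mathbf z}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}
\title{The minimum degree threshold for Hamilton cycles with large overlap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1\le d\le \ell<k$, we strengthen the lower bound of Han and Zhao on the minimum $d$-degree that forces a Hamilton $\ell$-cycle in a $k$-uniform hypergraph. We prove that the new bound is asymptotically best possible whenever $k-\ell\nmid k$ and $k-\ell\le c\sqrt{k-d}$, where $c>0$ is an absolute constant. When $d$ is small compared with $k-\ell$, the threshold exceeds both the connectivity barrier and the space barrier. The main tool is a stability theorem, with linear error, for a vertex-isoperimetric inequality.
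\end{abstract}

\maketitle

\section{Introduction}

Dirac \cite{Dirac} proved that minimum degree $n/2$ forces a Hamilton cycle in a graph of order $n\ge3$. Starting with Katona and Kierstead \cite{KK}, many authors have looked for the corresponding degree conditions in hypergraphs.

A \emph{$k$-graph} is a hypergraph whose edges all have $k$ vertices. Its \emph{minimum $d$-degree} $\delta_d$ is the least number of edges through a set of $d$ vertices. A \emph{Hamilton $\ell$-cycle} is a cyclic ordering of all the vertices together with a cyclic sequence of edges, each an interval of the ordering and each starting $k-\ell$ places after the previous one. For $n$ divisible by $k-\ell$, let $h_d^\ell(k,n)$ be the least $h$ such that $\delta_d\ge h$ forces a Hamilton $\ell$-cycle in a $k$-graph of order $n$. Throughout the paper we write
\[
s=k-\ell,\qquad t=k-d,\qquad k=qs+r\quad\text{with } 0\le r<s.
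\]

For $t=1$ the threshold is known asymptotically, by results of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} when $s\mid k$ and of K\"uhn, Mycroft and Osthus \cite{KMO} when $s\nmid k$. Han and Zhao gave a lower bound for all $d\le\ell$. To state it, let
\[
g(j,p)=\PP\big(j-s\le \Bin(t,p)\le j-1\big).
\]

\begin{theorem}\cite{HZ}\label{thm:HZ}
If $1\le d\le\ell<k$, then $h_d^\ell(k,n)\ge\big(1-\max_j g(j,1/2)+o(1)\big)\binom nt$.
\end{theorem}

For tight cycles ($s=1$) they also proved this with $\lceil t/2\rceil/(t+1)$ in place of $1/2$, and they left open whether the two bounds are optimal. The bound for tight cycles has since been shown to be optimal for $t=2$ \cite{RRRSS,PRRS,LS} and for $t=3$ \cite{LSV}. Lin, Wang, Zhang and Zhou \cite{LWZZ} proved the same for all odd $t$, provided that $d$ is at least a constant multiple of $\sqrt t$. For $s\nmid k$, the case $t=2$ was treated in \cite{HSW,LSloose}.

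Our lower bound is given by
\begin{equation}\label{eq:Gamma}
\Gamma=\Gamma(k,d,\ell)=\inf_{0<p<1}\ \max_{j\le\lceil T(p)\rceil}g(j,p),\qquad\text{where } T(p)=qsp+\min\{sp,r\}.
\end{equation}

\begin{theorem}\label{thm:lower}
If $1\le d\le\ell<k$, then $h_d^\ell(k,n)\ge(1-\Gamma+o(1))\binom nt$.
\end{theorem}

This contains both bounds of \cite{HZ}. Our main result is a matching upper bound.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. If $1\le d\le\ell<k$, $k-\ell\nmid k$ and $k-\ell\le c\sqrt{k-d}$, then, as $n\to\infty$,
\[
h_d^\ell(k,n)=(1-\Gamma+o(1))\binom n{k-d}.
\]
\end{theorem}

The next statement compares $\Gamma$ with the earlier bounds.

\begin{corollary}\label{cor}
We have $\Gamma=(1+o(1))s\sqrt{2/(\pi t)}$ as $s/\sqrt t\to0$. Moreover, the following hold if $s\le c\sqrt t$ and $c$ is small enough.
\begin{enumerate}[(i)]
\item If $e:=s-d-\min\{r,s-r\}\ge1$, then $\Gamma\le\big(1-\frac{e^2}{3t}\big)\max_jg(j,1/2)$.
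\item If $s\ge20$ and $d\le s/3$, then $\Gamma<\min_p\max_jg(j,p)$.
\end{enumerate}
\end{corollary}

All three results are proved in the next section.

\medskip
By (i), Theorem~\ref{thm:HZ} is not optimal when $d<s/2$ and $s\le c\sqrt t$. By (ii), it is not enough to replace $1/2$ by the best value of $p$, which gives the \emph{connectivity barrier} $1-\min_p\max_jg(j,p)$. The \emph{space barriers}, which consist of all $k$-sets with at least $j$ vertices in a set that is too small, give at most $12/13$ by Theorem~\ref{thm:Feige} below. Hence for each large $k$ there are $\Omega(k)$ pairs $(d,\ell)$ for which Theorem~\ref{thm:main} determines the threshold and the threshold exceeds both barriers. The extremal $k$-graph has two components, and the larger one only just lacks the space for a Hamilton cycle.

The closest earlier work is \cite{LWZZ}, from which we take the use of Harper's inequality and the idea of finding a large component by passing through vertex links. That inequality is not precise enough for us, because our extremal links need not be isoperimetrically optimal. The new ingredients are a linear stability theorem (Theorem~\ref{thm:stab}) and its application to fractional tilings (Lemma~\ref{lem:space}). Lang and Sanhueza-Matamala \cite{LSloose} showed that for $s\nmid k$ Hamiltonicity reduces to connectivity and fractional tilings. We include a direct proof of the form of this reduction that we need.

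One would like to know whether Theorem~\ref{thm:lower} is sharp for all $d\le\ell$, apart from the parity barrier $1/2$ when $s\mid k$. We do not prove this. Our argument needs $s/\sqrt t$ to be small, and we have not computed $c$. The hypothesis $s\nmid k$ is used only through Lemma~\ref{lem:walk}.

\section{The proofs}

\subsection{The construction}

We use the $k$-graphs of \cite[Proposition 2.2]{HZ} with a wider range for $|X|$.

\begin{proposition}\label{prop:cons}
Let $0<p<1$ and $j=\lceil T(p)\rceil$, and let $n$ be large. Fix a set $X$ of $\lceil pn\rceil-1$ out of $n$ vertices, and let $H$ consist of all $k$-sets $e$ with $|e\cap X|\notin\{j-s,\dots,j-1\}$. Then $H$ has no Hamilton $\ell$-cycle.
\end{proposition}

\begin{proof}
Along such a cycle, $|e\cap X|$ changes by at most $s$ at each step. So it is always at least $j$ or always at most $j-s-1$. The cycle has $n/s$ edges. Exactly $rn/s$ vertices lie in $q+1$ of them, and the others lie in $q$. Hence the average of $|e\cap X|$ is at most $T(|X|/n)<j$. It is also at least $qs|X|/n\ge T(p)-r-o(1)>j-s-1$, a contradiction.
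\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In this $k$-graph, a $d$-set with $i\ge0$ vertices in $X$ has degree $(1-g(j-i,p)+o(1))\binom nt$.
\end{proof}

\subsection{Tools}

Until the end of Section~\ref{sec:dom}, asymptotic notation refers to a sequence of parameters with $s/\sqrt t\to0$. A statement that holds eventually along every such sequence holds whenever $s\le c\sqrt t$, for some $c>0$.

Let $\Phi$ be the standard normal distribution function, let $I=\Phi'\circ\Phi^{-1}$, and let $\beta_0=\sqrt{2/(\pi t)}$. Extend $\beta(y,p)=\binom ty p^y(1-p)^{t-y}$ and $g(y,p)=\sum_{i=1}^s\beta(y-i,p)$ to real $y$ by the gamma function. Define the \emph{offset} $u(j,p)=tp-j+(s+1)/2$.

\begin{fact}\label{fact:bin}
Let $p=1/2+o(1)$ and $\sigma^2=tp(1-p)$.
\begin{enumerate}[(a)]
\item $\PP(\Bin(t,p)\ge j)=\Phi((tp-j+1/2)/\sigma)+o(t^{-1/2})$, uniformly over integers $j$.
\item If $z=y-tp=O(\sqrt t)$, then $\beta=(1+o(1))\beta_0e^{-2z^2/t}$ and
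\[
\partial_p\log\beta=\frac{tz}{\sigma^2},\quad
\partial_y\log\beta=-\frac{z+1/2-p}{\sigma^2}+O\Big(\frac{1+z^2}{t^2}\Big),\quad
\partial_y^2\log\beta=-\frac{4+o(1)}t.
\]
\item The sequence $(g(j,p))_j$ is log-concave. If $j-tp=o(\sqrt t)$, then
\[
\frac{g(j+1,p)}{g(j,p)}=1+\frac{4+o(1)}t\Big(u(j,p)-\frac12+o(1)\Big).
\]
\end{enumerate}
\end{fact}

Part (a) is the classical normal approximation \cite[Chapter VII]{Usp}, and (b) follows from Stirling's series. For (c), note that $g(j+1,p)-g(j,p)=\beta(j,p)-\beta(j-s,p)$ and integrate $\partial_y\log\beta$ over $[j-s,j]$.

An \emph{up-set} is a Borel subset of a cube $[0,1]^t$ that is closed under increasing a coordinate. Down-sets are defined analogously. We write $\mu$ for Lebesgue measure, and $A_i$ for the set of points that differ from some point of $A$ in at most $i$ coordinates. If $A$ is \emph{symmetric}, that is, invariant under permuting coordinates, we treat points as multisets and write $\z+v$ and $\z-v$ for adding and deleting a coordinate. The \emph{shadow} $\partial A$ consists of all points obtained from a point of $A$ by one deletion.

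Harper's inequality for the Hamming graph on $[N]^t$ (see also \cite[Section 2]{LWZZ}) takes the following form when an up-set is approximated from inside by grid cubes.

\begin{theorem}\cite{Harper}\label{thm:Harper}
For $0<\alpha<1$ let $\Psi_t(\alpha)=\min_{1\le j\le t}\beta(j-1,p_j)$, where $\PP(\Bin(t,p_j)\ge j)=\alpha$. Every up-set $A\subseteq[0,1]^t$ of measure $\alpha$ satisfies $\mu(A_1\setminus A)\ge\Psi_t(\alpha)$.
\end{theorem}

Uniformly for $\alpha$ in compact subsets of $(0,1)$, we have
\begin{equation}\label{eq:H1}
\Psi_t(\alpha)\ge(2-o(1))I(\alpha)/\sqrt t.
\end{equation}
Indeed, this is the local limit theorem if $tp_j(1-p_j)\to\infty$. If $tp_j(1-p_j)$ stays bounded, the Poisson limit keeps $\beta(j-1,p_j)$ away from zero. Moreover, $\Psi_t$ is concave, because $\frac{d}{d\alpha}\beta(j-1,p_j)=\frac{(j-1)(1-p_j)}{(t-j+1)p_j}-1$ is nonincreasing. Together with \eqref{eq:H1}, this gives
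\begin{equation}\label{eq:H2}
\frac{\sqrt t\,\Psi_t(\alpha)}{\min\{\alpha,1-\alpha\}}\to\infty\qquad\text{if }\min\{\alpha,1-\alpha\}\to0.
\end{equation}

We also need the following case of Feige's inequality.

\begin{theorem}\cite{Feige}\label{thm:Feige}
Let $\lambda>0$. If $Z$ is a sum of independent random variables, each of mean zero and each at least $-\lambda$, then $\PP(Z<\lambda/2)\ge1/13$.
\end{theorem}

For a function $F$ of independent variables, let $F=\sum_SF_{[S]}$ be its Hoeffding decomposition, and put $W(F)=\sum_{|S|=1}\|F_{[S]}\|_2^2$.

\subsection{Stability}

In this subsection $A\subseteq[0,1]^t$ is a symmetric up-set with
\begin{equation}\label{eq:hyp}
\mu(A)=1/2+o(1),\qquad\mu(A_s\setminus A)\le(1+o(1))s\beta_0.
\end{equation}
For $0\le i<s$ let $U_i=\partial A_i$. A point of $[0,1]^t$ lies in $A_{i+1}$ exactly when one of its deletions lies in $U_i$. Call the point \emph{$i$-mixed} if some but not all of its deletions lie in $U_i$. All $i$-mixed points lie in $A_{i+1}\setminus A_i$.

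\begin{lemma}\label{lem:rough}
The set $A$ differs in measure $o(1)$ from the set of points with at least $t/2$ coordinates above $1/2$. So do all the sets $A_i$ and $U_i\times[0,1]$, since they lie between $A$ and $A_s$.
\end{lemma}

\begin{proof}
Choose $i<s$ with $\mu(A_{i+1}\setminus A_i)\le(1+o(1))\beta_0$, and let $W=W(1_{A_i})$. Let $M_l$ and $Q_l$ be the conditional probabilities of $A_i$ and $A_{i+1}\setminus A_i$, given the first $l$ coordinates. Then $|M_{l+1}-M_l|\le\max\{Q_l,Q_{l+1}\}$. By Doob's inequality, $\max_lQ_l\le t^{-1/4}$ with probability $1-o(1)$.

Fix a small $\eps>0$. Let $\nu$ be the first $l$ with $|M_l-1/2|>\eps$ or $l=\lfloor\eps^3t\rfloor$. By symmetry and the Hoeffding decomposition, $\Var M_\nu\le\Var M_{\lfloor\eps^3t\rfloor}\le\eps^3W+\eps^6$. In particular, $\nu=\lfloor\eps^3t\rfloor$ with probability at least $1-\eps-o(1)$. We have $Q_\nu\ge\Psi_{t-\nu}(M_\nu)$ and $I(1/2+x)/I(1/2)=1-\pi x^2+O(x^4)$. Taking expectations and using \eqref{eq:H1}, we get
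\[
1+o(1)\ge\E Q_\nu/\beta_0\ge1+(1-\eps)\eps^3/2-(\pi+O(\eps^2))(\eps^3W+\eps^6)-o(1).
\]
As $\eps$ is arbitrary, $W\ge1/(2\pi)-o(1)$. The same bound then holds for $W(1_{U_i})$. Thus $h(v)=\mu\{\z:\z+v\in U_i\}-\mu(U_i)$ satisfies $\|h\|_2\ge(1-o(1))\beta_0/2$.

For a random point $(v_1,\dots,v_t)$, let $f_l$ be the indicator that deleting $v_l$ gives a point of $U_i$. Let $\bar f$ and $\bar h$ be the averages of the $f_l$ and of the $h(v_l)$. The variable
\[
\frac1t\sum_l(\bar f-f_l)h(v_l)=\frac1t\sum_l\Big(\frac12-f_l\Big)(h(v_l)-\bar h)
\]
has mean $(1-1/t)\|h\|_2^2$ and vanishes unless the point is $i$-mixed. Both $\bar h$ and the average of the $|h(v_l)|$ have variance at most $\|h\|_2^2/t$. By Cauchy--Schwarz,
\[
(1-1/t)\|h\|_2^2\le(1+o(1))\beta_0\|h\|_1/2+O(t^{-3/4})\|h\|_2.
\]
Hence $\|h\|_1\ge(1-o(1))\|h\|_2$. As $h$ is nondecreasing with mean zero, $h/\|h\|_2$ tends to $\operatorname{sgn}(v-1/2)$ in $L^2$. So $G=(t-1)^{-1/2}\sum_{l<t}\operatorname{sgn}(v_l-1/2)$ satisfies $\E(G1_{U_i})\ge(2\pi)^{-1/2}-o(1)=\E\max\{G,0\}-o(1)$. Since $G$ is asymptotically normal, $U_i$ differs from $\{G>0\}$ in measure $o(1)$.
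\end{proof}

Given $p$, call a coordinate \emph{high} if it exceeds $1-p$, and \emph{low} otherwise. The \emph{level} of a point is its number of high coordinates. Let $\alpha_i(y)$ and $\theta_i(y)$ be the conditional measures of $A_i$ and $U_i$ on level $y$, and put $\alpha_0(y)=\alpha_0(t)$ for $y>t$. Deleting a high coordinate, or adding a low one, shows that
\begin{equation}\label{eq:xi}
\xi_i^+(y):=\theta_i(y)-\alpha_i(y+1)\ge0,\qquad\xi_i^-(y):=\alpha_{i+1}(y)-\theta_i(y)\ge0.
\end{equation}
Let $J_0\in\{0,\dots,t,\infty\}$ be a random variable with distribution function $\alpha_0$. Put $m=\lfloor tp\rfloor$ and $K=\lfloor\sqrt t/10^4\rfloor$, and let $J$ be the point of $[m-K,m+K]$ nearest to $J_0$.

\begin{theorem}\label{thm:stab}
There are $p=1/2+o(1)$ and $0\le\delta=o(1)$ such that
\[
\E J=tp+o(\sqrt t),\qquad\Var J\le0.4t\delta,\qquad\PP(J\ne J_0)\le o(1)\delta,
\]
and $\mu(A_s\setminus A)\ge(1+\delta/10)\,g(\E J,p)$.
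\end{theorem}

\begin{proof}
\emph{The choice of $p$.} Let $a$ and $b$ be a random high and a random low coordinate, and let $\z_y\in[0,1]^{t-2}$ be a random point on level $y$, all independent. Define
\begin{align*}
\zeta^+(p)&=\sup_{v>1-p}\frac1s\sum_{i<s}\sum_y\PP(\z_y+v\notin U_i,\ \z_y+a\in U_i),\\
\zeta^-(p)&=\sup_{v\le1-p}\frac1s\sum_{i<s}\sum_y\PP(\z_y+v\in U_i,\ \z_y+b\notin U_i),
\end{align*}
where the value $v=1-p$ is omitted from the second supremum. Both functions are lower semicontinuous. The two events are disjoint, and both imply that $\z_y+b\notin U_i$ and $\z_y+a\in U_i$, which has probability $\theta_i(y+1)-\theta_i(y)$. Hence $\zeta^++\zeta^-\le1$.

Let $h(v)$ be the average over $i$ of $\mu\{\z:\z+v\in U_i\}-\mu(U_i)$. By Lemma~\ref{lem:rough}, $2h/\beta_0$ tends to $\operatorname{sgn}(v-1/2)$ in $L^2$, and by monotonicity also at every $v\notin\{0,1/2,1\}$. For a fixed small $\eps$, take $p=1/2+\eps$ and $v=(1-\eps)/2$. Then
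\[
(1-O(\eps))\beta_0\le\E h(a)-h(v)\le\zeta^+(p)\max_y\PP(\Bin(t-2,p)=y),
\]
so $\zeta^+(1/2+\eps)>1/2$. Similarly $\zeta^-(1/2-\eps)>1/2$. The sets $\{\zeta^+>1/2\}$ and $\{\zeta^->1/2\}$ are open and disjoint, so we may fix $p=1/2+o(1)$ with $\zeta^+(p),\zeta^-(p)\le1/2$.

By Lemma~\ref{lem:rough} and monotonicity, $\alpha_i(y)$ tends to $0$ for $y\le tp-\eps\sqrt t$ and to $1$ for $y\ge tp+\eps\sqrt t$. This holds for every fixed $\eps>0$, uniformly in $i\le s$. In particular $\E J=tp+o(\sqrt t)$. Define $\delta$ and $e(y)$ by
\[
s\delta=\sum_{i<s}\ \sum_{|y-m|\le2K}\big(\xi_i^+(y)+\xi_i^-(y)\big),\qquad e(y)=\alpha_s(y)-\alpha_0(y+s)\ge0.
\]
Telescoping \eqref{eq:xi} gives
\begin{equation}\label{eq:e}
\sum_{|y-m|\le3K/2}e(y)\le s\delta\le\sum_{|y-m|\le3K}e(y).
\end{equation}

\smallskip
\emph{The variance.} Let $\omega$ consist of independent random high coordinates $a_1,\dots,a_{t-1}$ and low coordinates $b_1,\dots,b_{t-1}$. Put $\omega(y)=(a_1,\dots,a_y,b_1,\dots,b_{t-1-y})$. Let $Y_i=\{y:m-K\le y+i+1<m+K\}$, let $F_i$ be the number of $y\in Y_i$ with $\omega(y)\notin U_i$, and let $F=\frac1s\sum_{i<s}F_i$. Then $2K\ge F_0\ge\dots\ge F_{s-1}\ge0$.

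We have $\alpha_0(y)\le\theta_i(y-i-1)\le\alpha_s(y-s)$. So by \eqref{eq:e}, $\E|F_0-F|\le s\delta$, and $m-K+F_0$ can be coupled with $J$ at mean distance at most $s\delta$. Therefore
\begin{equation}\label{eq:JF}
\Var J\le\Var F+O(Ks\delta)=\Var F+o(t\delta).
\end{equation}

For a variable $\omega_l$, let $D_l$ be the operator that subtracts from a function its average over $\omega_l$. Let $F^{(l)}$ be $F$ with $\omega_l$ replaced by $a$ if it is high, and by $b$ if it is low. Put $P=\sum_{S\ne\emptyset}F_{[S]}/|S|$. Since $\sum_lD_lP=F-\E F$ and $F^{(l)}$ does not depend on $\omega_l$,
\begin{equation}\label{eq:cov}
\Var F=\sum_l\E\big[(F-F^{(l)})D_lP\big].
\end{equation}
We bound $D_lP$ pointwise by a standard semigroup argument (compare \cite{IHV}). Obtain $\omega^\rho$ by keeping each variable with probability $\rho$ and resampling it otherwise, and let $\kappa_l$ be the indicator that $\omega_l$ is kept. Then $P=\int_0^1(\E[F(\omega^\rho)\mid\omega]-\E F)\,d\rho/\rho$, and so
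\[
D_lP=\int_0^1\frac{\E[(F(\omega^\rho)-K)(\kappa_l-\rho)\mid\omega]}{\rho(1-\rho)}\,d\rho.
\]
By Bessel's inequality, the vector $(D_lP)_l$ has Euclidean norm at most $K\int_0^1(\rho(1-\rho))^{-1/2}d\rho=\pi K$. Hence
\begin{equation}\label{eq:grad}
\sum_l|D_lP|\le\pi K\sqrt{2t}\quad\text{everywhere}.
\end{equation}

Next we split $F-F^{(l)}$ into two parts. Fix $i$, and call $y\in Y_i$ \emph{active} if $\omega(y)+a$ is $i$-mixed. Let $R_i^+$ count, over all active $y$, how many of the following three conditions hold:
\[
\omega(y)\in U_i,\qquad\omega(y)+a-a_y\in U_i,\qquad\omega(y)+a-b_{t-1-y}\notin U_i.
\]
Together with $y$ being active, they have probabilities at most $\xi_i^+(y)$, $\xi_i^+(y)$ and $\xi_i^-(y+1)$. The points $\omega(y)+a-b_{t-1-y}=\omega(y+1)+a-a_{y+1}$ increase with $y$. So the last two conditions fail together for at most one $y$, and there are at most $1+R_i^+$ active values.

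Replacing a high variable $\omega_l$ by $a$ affects $F_i$ only at active $y$, and it can increase $F_i$ only where the first condition holds. So if $G_{i,l}$ is the indicator of $F_i>F_i^{(l)}$, then $|F_i-F_i^{(l)}-G_{i,l}|\le R_i^+$. If $G_{i,l}=1$, then $\omega(y)\notin U_i$ and $\omega(y)+a-\omega_l\in U_i$ for some $y\in Y_i$ such that $\omega(y)$ uses $\omega_l$. Therefore
\[
\sum_{l\text{ high}}\E G_{i,l}\le\sum_{y\in Y_i}y\,\xi_i^+(y),\qquad\frac1s\sum_{i<s}\E[G_{i,l}\mid\omega_l]\le\zeta^+(p).
\]
Low variables are treated symmetrically, using $\omega(y)+b$ and letting $-G_{i,l}$ be the indicator of $F_i<F_i^{(l)}$. Averaging over $i$, we obtain variables $G_l$ and $R$ with $|F-F^{(l)}-G_l|\le R$ for all $l$ and, almost surely,
\[
\E R\le4\delta,\qquad|G_l|\le1,\qquad\big|\E[G_l\mid\omega_l]\big|\le\tfrac12,\qquad\mathcal E:=\sum_l\E|G_l|\le\big(\tfrac12+o(1)\big)t\delta.
\]

Write $V=\Var F$, $W=W(F)$ and $Z=\sum_l\|\E[G_l\mid\omega_l]\|_2^2\le\mathcal E/2$. Split $G_l$ and $D_lP$ into their conditional expectations given $\omega_l$ and the orthogonal remainders. For the functions $D_lP$, the squared norms of the first parts sum to $W$, and those of the remainders sum to at most $(V-W)/2$. By Cauchy--Schwarz,
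\[
\sum_l\E[G_lD_lP]\le\sqrt{ZW}+\sqrt{(\mathcal E-Z)(V-W)/2}\le\sqrt{V(\mathcal E+Z)/2}\le\sqrt{3V\mathcal E/4}.
\]
Now \eqref{eq:cov} and \eqref{eq:grad} give $V\le\sqrt{3V\mathcal E/4}+18K\sqrt t\,\delta$. Hence $V\le3\mathcal E/4+36K\sqrt t\,\delta\le0.39t\delta$, and $\Var J\le0.4t\delta$ by \eqref{eq:JF}.

\smallskip
\emph{The tails.} Let $K/2\le|y-m|\le3K/4$. Apply Theorem~\ref{thm:Harper} and \eqref{eq:H2} to $A_i$ inside the box where exactly the first $y$ coordinates are high. For some $\lambda\to\infty$ we get
\[
\alpha_{i+1}(y)-\alpha_i(y)\ge\lambda\min\{\alpha_i(y),1-\alpha_i(y)\}/\sqrt t.
\]
The minimum is at least $\PP(J_0<m-K)$ if $y<m$, and at least $\PP(J_0>m+K)-e(y)$ if $y>m$. Sum over $i$ and $y$. By \eqref{eq:e} and Chebyshev's inequality,
\[
\frac{\lambda s}{\sqrt t}\Big(\frac K5\PP(J\ne J_0)-s\delta\Big)\le s\,\PP(|J-m|\ge K/3)+s\delta=O(s\delta).
\]
Thus $\PP(J\ne J_0)\le o(1)\delta$.

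\smallskip
\emph{The boundary.} With $g(\infty,p)=0$, we have
\[
\mu(A_s\setminus A)=\E g(J_0,p)+\sum_y\beta(y,p)e(y).
\]
By \eqref{eq:e} and Fact~\ref{fact:bin}(b), the sum is at least $0.99s\beta_0\delta$. Replacing $J_0$ by $J$ costs $o(s\beta_0\delta)$. Also $\partial_y^2g\ge-(4+o(1))s\beta_0/t$ on $[m-K,m+K]$, so $\E g(J,p)\ge g(\E J,p)-(0.8+o(1))s\beta_0\delta$. As $g(\E J,p)=(1+o(1))s\beta_0$, the required inequality follows. By \eqref{eq:hyp}, it implies $\delta=o(1)$.
\end{proof}

\subsection{Dominant sets}\label{sec:dom}

Let $t/4\le\tau\le t$. We call a symmetric up-set or down-set $A\subseteq[0,1]^\tau$ \emph{dominant} if
\[
\mu(A)\ge(1-\Gamma)/2\qquad\text{and}\qquad\mu(A_s\setminus A)<\Gamma.
\]
The only property of $\Gamma$ used in the next lemma is that $\Gamma\le\max_jg(j,p)$ for all $p$. This maximum does not decrease when $t$ is replaced by $\tau$, so the lemma also holds in dimension $\tau$.

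\begin{lemma}\label{lem:round}
Let $A\subseteq[0,1]^t$ be a dominant up-set with $\mu(A)\le1/2+o(1)$, and take $p,\delta,J$ from Theorem~\ref{thm:stab}. Let $j$ be an integer nearest to $\E J$, let $C$ be a sufficiently large constant, and put $p_1=p+(j-\E J)/t-C\delta/\sqrt t$. Then
\begin{enumerate}[(a)]
\item $(1+\delta/20)\,g(j,p_1)<\Gamma$;
\item $\mu(A_i)\ge\PP(\Bin(t,p_1)\ge j-i)$ for $0\le i\le s$, and $\mu(\partial A)\ge\PP(\Bin(t-1,p_1)\ge j-1)$;
\item $u(j,p_1)\ge1/2-o(1)$ and $g(j,p_1)<g(j+1,p_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $A$ satisfies \eqref{eq:hyp}. Since $J$ is integer-valued,
\begin{equation}\label{eq:int}
|\E J-j|\le\E|J-j|\le\E(J-j)^2\le2\Var J\le t\delta.
\end{equation}
Let $p_0=p+(j-\E J)/t$ and $p_2=p_0+C\delta/\sqrt t$. For $y-tp=o(\sqrt t)$, Fact~\ref{fact:bin}(b) gives
\begin{equation}\label{eq:move}
(\partial_y+t^{-1}\partial_p)\log\beta=o(1/t),\qquad\partial_p\log\beta=o(\sqrt t).
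\end{equation}
Hence $g(j,x)=(1+o(\delta))g(\E J,p)$ for all $x\in[p_1,p_2]$, and (a) holds with any such $x$ in place of $p_1$.

By \eqref{eq:xi}, $\mu(A_i)\ge\PP(\Bin(t,p)\ge J_0-i)$, with equality for $i=0$, and $\mu(\partial A)\ge\PP(\Bin(t-1,p)\ge J_0-1)$. Replace $J_0$ by $J$, and expand these tails about $(j,p)$. Their second differences in $j$ are $O(1/t)$. Up to $O(1/t)$, their first differences in $j$ equal $-1/t$ times their derivatives in $p$. So by \eqref{eq:int}, replacing $(J_0,p)$ by $(j,p_0)$ changes them by $O(\delta)$. As the derivatives in $p$ are $\Theta(\sqrt t)$, we obtain (b), and also $\mu(A)\le\PP(\Bin(t,p_2)\ge j)$.

Let $\sigma^2=tp_2(1-p_2)$. Fact~\ref{fact:bin}(a) gives $\Gamma\le2\Phi(s/2\sigma)-1+o(t^{-1/2})$, and hence
\[
\Phi\big((u(j,p_2)-s/2)/\sigma\big)\ge\mu(A)-o(t^{-1/2})\ge\Phi(-s/2\sigma)-o(t^{-1/2}).
\]
So $u(j,p_2)\ge-o(1)$. For every $x\in[p_1,p_2]$ we have $g(j,x)<\Gamma$, so $j$ does not maximize $g(\cdot,x)$ over the integers. By Fact~\ref{fact:bin}(c), $|u(j,x)|\ge1/2-o(1)$. By continuity $u(j,p_1)\ge1/2-o(1)$. Then $g(j-1,p_1)<g(j,p_1)$, and log-concavity gives $g(j,p_1)<g(j+1,p_1)$.
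\end{proof}

\begin{lemma}\label{lem:meet}
Let $A\subseteq[0,1]^{\tau'}$ be a dominant up-set and $B\subseteq[0,1]^\tau$ a dominant down-set, where $\tau'\in\{\tau-1,\tau\}$. Then some point of $A$ and some point of $B$ have, as multisets, $\tau'-s+1$ coordinates in common.
\end{lemma}

\begin{proof}
Suppose not. Then $A_{s-1}$ is disjoint from $B$ if $\tau'=\tau$, and from $\partial B$ otherwise. So $\mu(A)$ and $\mu(B)$ are $1/2+o(1)$. Apply Lemma~\ref{lem:round} to $A$ and to the reflection of $B$. We obtain $j,p_1,\delta$ and $j',p_1',\delta'$, with offsets $u,u'$ and standard deviations $\sigma,\sigma'$. The offsets lie between $1/2-o(1)$ and $o(\sqrt t)$. By Lemma~\ref{lem:round}(b) and Fact~\ref{fact:bin}(a), disjointness gives
\begin{equation}\label{eq:uu}
\frac{u+s/2-1}\sigma+\frac{u'-s/2+(\tau-\tau')/2}{\sigma'}\le o(t^{-1/2}).
\end{equation}
Let $\sigma_0=\sqrt\tau/2$. By Fact~\ref{fact:bin}(a), the inequality $g(j,p_1)<\Gamma$ implies
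\[
2\Phi(s/2\sigma)-O(su^2t^{-3/2})\le2\Phi(s/2\sigma_0)+o(t^{-1/2}).
\]
So $0\le s(\sigma_0/\sigma-1)=o(u)$, and likewise for $\sigma'$. Thus \eqref{eq:uu} becomes $u+u'+(\tau-\tau')/2\le1+o(u+u')$. This forces $\tau'=\tau$ and $u,u'=1/2+o(1)$.

By Fact~\ref{fact:bin}(c), we now have $\Gamma\le g(j+1,p_1)=(1+o(1/t))g(j,p_1)$. So $\delta=o(1/t)$, and similarly $\delta'=o(1/t)$. Let $Y$ and $Y'$ count the coordinates above $1-p_1$ and below $p_1'$. By \eqref{eq:int}, $\E|J-j|=o(1)$ and $p_1-p=o(1/t)$. Hence the set $\{Y\ge j-s+1\}\setminus A_{s-1}$ has measure $o(t^{-1/2})$, and so has $\{Y'\ge j'\}\setminus B$. Therefore
\begin{equation}\label{eq:YY}
\PP(Y=j-s+1,\ Y'\ge j')=o(t^{-1/2}).
\end{equation}

Let $\kappa=j+j'-s-\tau$, so that $\tau(p_1+p_1'-1)=\kappa+o(1)$. Suppose that $\kappa\ne0$, and condition on $Y=j-s+1$, an event of probability $\Theta(t^{-1/2})$. The number $N$ of coordinates between $1-p_1$ and $p_1'$ is then binomial, with success probability $o(1)$ and mean $|\kappa|+o(\sqrt{|\kappa|})$. The event $Y'\ge j'$ says that $N\ge\kappa+1$ if $\kappa>0$, and that $N\le|\kappa|-1$ if $\kappa<0$. By the Poisson or normal limit, it has probability $\Omega(1)$. This contradicts \eqref{eq:YY}, so $\kappa=0$.

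Now Lemma~\ref{lem:round}(b) gives $\PP(\Bin(\tau,p_1)>j-s)+\PP(\Bin(\tau,1-p_1')\le j-s)\le1$, that is, $p_1\le1-p_1'$. On the other hand, Lemma~\ref{lem:round}(c) says that the increasing function $\beta(j,x)/\beta(j-s,x)$ is greater than $1$ at $x=p_1$ and less than $1$ at $x=1-p_1'$. This is a contradiction.
\end{proof}

Let $\Lambda(y)=\max\{\frac q{q+1}y,\ y-r\}$. This function is convex, $\Lambda(0)=0$, $\Lambda(k)=qs$, and its slopes are $1-O(s/t)$. Moreover,
\begin{equation}\label{eq:LT}
\Lambda(j)\ge\Lambda(k)p\iff j\ge T(p).
\end{equation}
For a multiset of reals $w_1\ge w_2\ge\dots$, put $L(w_1,w_2,\dots)=\sum_i(\Lambda(i)-\Lambda(i-1))w_i$.

\begin{lemma}\label{lem:space}
Let $A\subseteq[0,1]^t$ be a dominant up-set, and let $w:[0,1]\to[0,\infty)$ be nondecreasing with mean $\bar w$. Then some $\mathbf v\in A$ satisfies $L(w(v_1),\dots,w(v_t))\le\Lambda(k)\bar w$.
\end{lemma}

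\begin{proof}
Suppose not, and let $D=\min\{\Lambda(k)-\Lambda(t),3s\}\ge1$. Then
\begin{equation}\label{eq:L}
L(w(v_1),\dots,w(v_t))>(\Lambda(t)+D)\bar w\qquad\text{for all }\mathbf v\in A.
\end{equation}

We first show that $\mu(A)\le1/2+o(1)$. The coefficients of $L$ are nondecreasing, so $L\le\frac{\Lambda(t)}t\sum_iw(v_i)$. Hence $\sum_iw(v_i)>(t+1)\bar w$ on $A$. The function $w'=\max\{w,w(1/2t)\}$ has mean $\bar w'\le(1+1/t)\bar w$, so $\sum_iw'(v_i)>t\bar w'$ on $A$. Let $\psi$ map $(1-5/t,1]$ linearly onto $(0,1/2t]$ and fix all other points, and let $\rho$ be the length of the range of $w'\circ\psi$. If $\psi(\mathbf v)\in A$, then $\sum_iw'(\psi(v_i))$ exceeds its mean by more than $5\rho$. This has probability at most $1/2$, by Cantelli's inequality if the standard deviation is at most $5\rho$, and by the Berry--Esseen theorem otherwise.

Now apply $\psi$ to one coordinate at a time. If the point leaves $A$ at step $i$, it lands in $A_1\setminus A$ with $i$th coordinate at most $1/2t$. Let $N$ be the number of coordinates that are at most $1/2t$. After each step the law of the point has density at most $11^N$. By Cauchy--Schwarz,
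\[
\mu(A)\le1/2+\E[N\,11^N1_{A_1\setminus A}]=1/2+o(1).
\]

We may therefore take $p,\delta,J$ from Theorem~\ref{thm:stab}. We claim that
\begin{equation}\label{eq:claim}
\E\Lambda(J)\ge(\Lambda(t)+D)p-O(\sqrt t\,\delta).
\end{equation}
Let $w_+$ and $w_-$ be the means of $w$ on high and on low coordinates. By \eqref{eq:L}, $w$ is not almost everywhere constant, so we may assume $w_+-w_-=1$. Take independent random high coordinates $a_i$ and low coordinates $b_i$. Let $f_y$ be the indicator of $(a_1,\dots,a_y,b_1,\dots,b_{t-y})\in A$, and put
\[
M_y=\frac{\Lambda(y)}y\sum_{i\le y}w(a_i)+\frac{\Lambda(t)-\Lambda(y)}{t-y}\sum_{i\le t-y}w(b_i)-(\Lambda(t)+D)\bar w.
\]
Averaging the coefficients of $L$ within the two groups can only increase $L$. So $M_y>0$ whenever $f_y=1$. Also
\[
\E M_y=\Lambda(y)-(\Lambda(t)+D)p-Dw_-=y-m-Dw_-+O(s).
\]

Let $c_y=\operatorname{Cov}(f_y,w(b_1))$. We have $f_{y+1}\ge f_y$ and $\operatorname{Cov}(f_y,w(a_1))\ge0$, and $\Lambda(y)/y$ is nondecreasing. Hence
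\[
\E[M_{y+1}f_{y+1}]-\E[M_yf_y]\ge\E[(M_{y+1}-M_y)f_y]\ge(\Lambda(y+1)-\Lambda(y))\alpha_0(y)-c_y.
\]
Sum over $m-K\le y<m+K$. With $x^-=\max\{-x,0\}$, we get
\begin{equation}\label{eq:wald}
\E\Lambda(J)\ge(\Lambda(t)+D)p+Dw_--\sum_yc_y-\E M_{m+K}^-.
\end{equation}
Since $0\le w(b_1)\le w_-+1$, we have $\Var w(b_1)\le w_-$. By symmetry among the $b_i$, it follows that $c_y^2\le\alpha_0(y)(1-\alpha_0(y))w_-/(t-y)$. If $J'$ is an independent copy of $J$, then $\sum_y\alpha_0(y)(1-\alpha_0(y))=\frac12\E|J-J'|\le\Var J$. Thus
\[
\sum_yc_y\le(6Kw_-\Var J/t)^{1/2}\le w_-+O(\sqrt t\,\delta).
\]
To prove \eqref{eq:claim}, it remains to show that $\E M_{m+K}^-=O(K\delta)$.

Let $y=m+\lfloor K/100\rfloor$ and $Z=M_y-\E M_y$. By Chebyshev's inequality, $\eta:=\PP(M_y\le0)\le\PP(J>y)=O(\delta)$. The variable $Z$ is a sum of independent centred terms, each at least $-\lambda$, where $\lambda=\max\{1,w_-\}$. If $Dw_->K/40$, then $-\E M_y\ge Dw_-/2\ge\lambda/2$, and Theorem~\ref{thm:Feige} gives $\eta\ge1/13$, which is false. So $\lambda$ and $Dw_-$ are at most $K/40$. Also $\PP(Z\le-K/40)\le\eta$.

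Consider a random walk with at most $t/3$ steps, all of the form $w(a_i)-w_+$ or all of the form $w(b_i)-w_-$. Up to a factor in $[1/2,1]$, its steps are terms of $Z$. If it reaches $(-\infty,-3K/40]$, apply Theorem~\ref{thm:Feige} to the terms of $Z$ that are unused at that time: with conditional probability at least $1/13$, we have $Z\le-K/40$. So the walk reaches this half-line with probability at most $13\eta$. It overshoots by at most $K/40$. By the Markov property, its end point $\Sigma$ satisfies $\PP(\Sigma\le-iK/10)\le(13\eta)^i$ for all $i\ge1$, and so $\E(\Sigma+K/10)^-=O(K\delta)$. Now $M_{m+K}-\E M_{m+K}$ is a combination of four such end points with coefficients in $[0,1]$, and $\E M_{m+K}\ge4K/10$. This proves \eqref{eq:claim}.

By \eqref{eq:int} and \eqref{eq:claim}, Lemma~\ref{lem:round} with $C$ large gives $\Lambda(j)\ge(\Lambda(t)+D)p_1$. If $D=3s$, then $j\ge t\Lambda(j)/\Lambda(t)\ge(t+3s)p_1$. So $u(j,p_1)<0$, contrary to Lemma~\ref{lem:round}(c). Otherwise $j\ge T(p_1)$ by \eqref{eq:LT}. Then Lemma~\ref{lem:round}(c) and log-concavity give $\Gamma\le\max_{i\le j}g(i,p_1)=g(j,p_1)$, contrary to Lemma~\ref{lem:round}(a).
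\end{proof}

\subsection{Components and walks}

Choose $c$ so that Lemmas~\ref{lem:meet} and \ref{lem:space} hold whenever $s\le c\sqrt t$. By \eqref{eq:H1}, we may also assume that $\Gamma<s/\sqrt t<0.01$, and that $\Psi_{\lceil t/4\rceil}\ge1/\sqrt t$ on $[1/4,3/4]$. Fix $k,d,\ell$ as in Theorem~\ref{thm:main}, and fix $\eps>0$.

A $k$-graph on $N$ vertices is \emph{good} if $\delta_d\ge(1-\Gamma+\eps)\binom{N-d}t$. Its \emph{components} are the classes of edges under the equivalence relation generated by $|e\cap e'|\ge\ell$. A \emph{tile} on an edge $e$ is a vector, indexed by the vertices, that equals $q$ on $(q+1)r$ vertices of $e$, equals $q+1$ on the other $q(s-r)$ vertices of $e$, and vanishes outside $e$.

\begin{proposition}\label{prop:comp}
For large $N$, every good $k$-graph $R$ on $N$ vertices has a component $C(R)$ that contains more than half of the edges through each $d$-set. Moreover,
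\begin{enumerate}[(a)]
\item if $R-v$ is good, then $C(R-v)\subseteq C(R)$;
\item the all-ones vector is a nonnegative combination of tiles on edges of $C(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify the vertex set with $[N]$. Given a family $\mathcal A$ of $\tau$-sets, apply the usual shifts towards larger vertices until it is stable. Let $A$ be the symmetric up-set generated by the open cubes $\prod_{v\in a}((v-1)/N,v/N)$, where $a$ runs over the shifted family. Shifting preserves size. The lower or upper shadow of a shift is contained in the shift of that shadow, and shadows of stable families are stable. So, up to $O(1/N)$, $\mu(A)$ is the density of $\mathcal A$, and $\mu(A_s)$ is at most the density of the $\tau$-sets $a'$ with $|a'\setminus a|\le s$ for some $a\in\mathcal A$.

As in \cite{LSV}, we may at the same time shift a second family $\mathcal B$ in the opposite direction, which gives a down-set $B$. Opposite shifts keep disjoint families disjoint. Hence, if no member of $\mathcal A$ shares $h$ vertices with a member of $\mathcal B$, then the same holds after shifting, and no point of $A$ shares $h$ coordinates with a point of $B$.

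Call a set $S$ of $k-\tau$ vertices \emph{rich} if it lies in at least $(1-\Gamma+\eps)\binom{N-|S|}\tau$ edges. For a rich $S$ and a union $E$ of components, consider the link $\mathcal A=\{e\setminus S:S\subseteq e\in E\}$. Then $\mu(A_s\setminus A)\le\Gamma-\eps+O(1/N)$. If $E$ contains at least half of the edges through $S$, then $A$ is dominant. So by Lemma~\ref{lem:meet}, two such links $\mathcal A$ and $\mathcal B$, of uniformities $\tau'\in\{\tau-1,\tau\}$ and $\tau$, have members $a$ and $b$ with
\begin{equation}\label{eq:near}
|a\setminus b|\le s-1.
\end{equation}

Let $S_t$ be any $d$-set and $t_0=\lceil t/4\rceil$. By averaging, there are rich sets $S_t\subset S_{t-1}\subset\dots\subset S_{t_0}$ with $|S_\tau|=k-\tau$. Some component $C$ contains more than half of the edges through $S_{t_0}$. Otherwise some union of components contains between a third and two thirds of them, and $s$ applications of Theorem~\ref{thm:Harper} give $\mu(A_s\setminus A)\ge s/\sqrt t>\Gamma$ for its link.

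If $C$ contains more than half of the edges through $S_{\tau-1}$, then the same holds for $S_\tau$. Otherwise \eqref{eq:near} gives edges $S_{\tau-1}\cup a\in C$ and $S_\tau\cup b\notin C$ with at least $\ell$ common vertices. So $C$ contains more than half of the edges through $S_t$. By \eqref{eq:near} again, two $d$-sets that differ in one vertex have the same majority component. This defines $C(R)$. For (a), apply \eqref{eq:near} to the links of a single $d$-set in $C(R-v)$ and in $C(R)$. The deleted vertex only adds errors $O(1/N)$.

For (b) we use duality as in \cite{AFHRRS}. If (b) fails, Farkas' lemma gives vertex weights $w$ with negative mean $\bar w$ and nonnegative inner product with every tile. Then $L(w(v):v\in e)>\Lambda(k)\bar w$ for all $e\in C(R)$. This inequality is unchanged when a constant is added to $w$. So we may assume that $w(1)\le\dots\le w(N)$ and $w(d)=0$.

Raise the negative weights to zero, by $\Delta$ in total. For $e\supseteq[d]$, the left side grows by at least $\Delta/2$ and the right side by at most $k\Delta/N$. So $L(w(v):v\in a)>\Lambda(k)\bar w$ for all $a$ in the link of $[d]$ in $C(R)$, and shifting preserves this. The resulting dominant up-set, together with the function $x\mapsto w(\lceil Nx\rceil)$, where $w(0)=0$, contradicts Lemma~\ref{lem:space}.
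\end{proof}

A \emph{walk} starts with an ordered edge and repeatedly appends $s$ vertices in such a way that the last $k$ vertices form an edge. It is a \emph{path} if no vertex repeats, and it is \emph{closed} if it ends with the ordered edge with which it starts. The \emph{vector} of a closed walk records how often each vertex is appended.

\begin{lemma}\label{lem:walk}
Let $s\nmid k$, and let $C$ be a component that covers all the vertices. Then any two ordered edges of $C$ are joined by a walk, and every tile on an edge of $C$ is the vector of a closed walk. Moreover, every integer vector with sum $s$ is an integer combination of vectors of closed walks in $C$.
\end{lemma}

\begin{proof}
We can always append the first $s$ vertices of the current edge, in any order. In $k$ such steps we can perform any permutation of a cyclic interval of $s$ positions that starts just after a multiple of $\gcd(k,s)$. As $\gcd(k,s)<s$, this gives all adjacent transpositions. So an edge can be reordered arbitrarily, in a number of steps divisible by $k$. The first claim follows. Making one step and then undoing it gives a closed walk whose number of steps is $1$ modulo $k$. There is also one with $k$ steps.

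Split an edge into $r$-sets $P_i$, indexed modulo $q+1$, and $(s-r)$-sets $Q_i$, indexed modulo $q$. Then $P_1Q_1P_2Q_2\cdots$ is a walk that closes after $q(q+1)$ steps, and its vector is the corresponding tile. Differences of tiles give $1_u-1_v$ for $u,v$ in a common edge, and hence for all $u,v$. With the two closed walks above, this proves the last claim.
\end{proof}

\subsection{Proofs of the main results}

We use the absorbing method of \cite{RRS} and the supersaturated form of a theorem of Erd\H{o}s \cite{Erdos,ES}: for fixed $N$ and $m$, any $\Omega(n^N)$ sequences of $N$ vertices contain $\Omega(n^{mN})$ products $V_1\times\dots\times V_N$ of disjoint $m$-sets. By the pigeonhole principle, we may first assume that all the sequences span the same labelled $k$-graph together with a bounded set of fixed vertices. A walk in this $k$-graph then lifts to a path in each product, provided it uses each fixed vertex at most once and each other vertex at most $m$ times. If it has $i$ entries that are not fixed, we obtain $\Omega(n^i)$ paths. We refer to this as \emph{blowing up}.

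\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:lower}, it suffices to find a Hamilton $\ell$-cycle in every $k$-graph $H$ of large order $n$ with $s\mid n$ and $\delta_d(H)\ge(1-\Gamma+2\eps)\binom nt$. Choose constants
\[
\eps,1/k\gg1/N\gg1/L\gg\lambda_1\gg\gamma_1\gg\gamma_2\gg\eta\gg\lambda_2\gg1/m\gg1/n.
\]
Call a vertex set $W$ good if $H[W]$ is good, and write $C(W)=C(H[W])$. By standard concentration and a union bound over $d$-sets, a random set of any given size between $N$ and $2N$ is good with probability at least $1-e^{-\sqrt N}$. This remains true if the set is required to contain a given vertex.

Call a good $N$-set $W$ \emph{central} if the following holds for at least two thirds of all $N$-sets $W'$: the set $W'$ is good and disjoint from $W$, and $C(W)\cup C(W')$ lies in one component of $H[W\cup W']$. Take random disjoint sets $W$ and $W'$, where $W$ contains a given vertex $v$. Grow each of them to $W\cup W'$, one random vertex at a time, adding $v$ to $W'$ first. With probability at least $1-3Ne^{-\sqrt N}$ all the sets that arise are good. By Proposition~\ref{prop:comp}(a) and Markov's inequality, all but an $N^{-2}$ fraction of the $N$-sets through $v$ are central.

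\smallskip
\emph{Connecting.} A \emph{witness} for an ordered edge $e$ is a central set $W$, disjoint from $e$, such that $H[e\cup W]$ has walks from $e$ to $C(W)$ and from $C(W)$ to $e$, each using the vertices of $e$ only once. Call $e$ \emph{$\lambda$-connectable} if it has at least $\lambda n^N$ witnesses.

Let $W_1$ and $W_2$ be witnesses for two disjoint $\lambda$-connectable edges. At least a third of all sets $W'$ satisfy the condition above for both $W_1$ and $W_2$. By Lemma~\ref{lem:walk}, each such triple gives a walk between the two edges, and only $O(n^{3N-1})$ triples have overlaps. Blowing up, we join the edges by $\Omega(n^i)$ paths with $i$ inner vertices, for some $1\le i\le L$. The implied constant depends only on $\lambda$ and $N$.

Call a central set $W$ \emph{$\lambda$-excellent} if all ordered edges of $C(W)$ are $\lambda$-connectable. For every $\eta'>0$, at most $\eta'n^N$ central sets fail to be $\lambda$-excellent, provided that $\lambda$ is small enough. Otherwise, blow up these sets with parts of size two. Each product contains an edge that is not $\lambda$-connectable in one transversal, and the opposite transversal is a witness for it. So there are only $O(\lambda n^{2N})$ such products, a contradiction. Thus at least half of all $N$-sets are $\lambda_1$-excellent, and all but $\eta n^N$ central sets are $\lambda_2$-excellent.

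Select each vertex with probability $\gamma_2$. By concentration, we obtain a \emph{reservoir} of at most $2\gamma_2n$ vertices through which any two disjoint $\lambda_2$-connectable edges can be joined, even if $Ln/m$ of its vertices are forbidden.

\smallskip
\emph{Absorbing.} An \emph{absorber} for an $s$-set $Z$ is a path that avoids $Z$ and has $\lambda_1$-connectable end edges, such that its vertices together with $Z$ span a path with the same ordered end edges.

At least a third of all $N$-sets $W$ are $\lambda_1$-excellent, avoid $Z$, and have $W\cup\{z\}$ good for all $z\in Z$. Among the $(k-1)$-subsets of such a $W$, the shadow of $C(W)$ has density at least $0.4$, and the link of $z$ has density at least $0.9$. So there are $e_z\in C(W)$ and $z'\in e_z$ such that $e_z-z'+z\in H$.

Take a walk through all ordered edges of $C(W)$ that includes, for each $z$, a separate long stretch inside $e_z$. By Lemma~\ref{lem:walk}, $\sum_z1_{z'}=\mathbf x-\mathbf y$, where $\mathbf x$ and $\mathbf y$ are sums of vectors of closed walks. Form one walk by inserting the closed walks of $\mathbf y$, away from these stretches. Form another by inserting those of $\mathbf x$ and replacing, for each $z$, an occurrence of $z'$ in the middle of its stretch by $z$. The two walks have the same ends and use each vertex of $W$ equally often. Blowing up gives $\Omega(n^i)$ absorbers for $Z$ on $i$ vertices, for some $i\le L$.

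For each $i\le L$, select each sequence of $i$ vertices outside the reservoir with probability $\gamma_1n^{1-i}$. The expected number of intersecting pairs is $O(\gamma_1^2n)$. Discard these pairs, and all sequences that are not absorbers. With positive probability, what remains is a family of at most $2L\gamma_1n$ disjoint absorbers that contains at least $\gamma_1^2n$ absorbers for every $Z$. Join them greedily into one path $P_0$ that avoids the reservoir.

\smallskip
\emph{Covering.} Consider the $N$-graph of $\lambda_2$-excellent sets on the vertices outside $P_0$ and the reservoir, and apply the weak hypergraph regularity lemma with parameter $\eta$. Let the reduced $N$-graph consist of the regular tuples of density at least $1/2$. Each vertex lies in all but a $2N^{-2}$ fraction of the possible central sets, and at most $\eta n^N$ central sets are not $\lambda_2$-excellent. So after deleting at most a $\gamma_2$ fraction of the clusters, the reduced $N$-graph has order divisible by $N$ and relative minimum vertex degree above $1-1/N$. By a theorem of Daykin and H\"aggkvist \cite{DH}, it has a perfect matching. By Erd\H{o}s's theorem, we can greedily cover all but a $\gamma_2$ fraction of each matched tuple by disjoint blow-ups of $\lambda_2$-excellent sets, with parts of size $m$.

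Consider such a blow-up of a set $W$. Take a walk through all ordered edges of $C(W)$ that uses each vertex at most $L$ times. For each tile with coefficient $x$ in Proposition~\ref{prop:comp}(b), insert its closed walk $\lfloor(m-L)x\rfloor$ times. The result lifts to a path that has $\lambda_2$-connectable ends and misses at most $\gamma_2m$ vertices of the blow-up.

Join $P_0$ and all these paths through the reservoir into one $\ell$-cycle. At most $6\gamma_2n$ vertices remain, and their number is divisible by $s$. Split them into $s$-sets and assign a different absorber in $P_0$ to each. This gives a Hamilton $\ell$-cycle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We again let $s/\sqrt t\to0$. Since $T(p)\ge(t+1)p$, the maximum in \eqref{eq:Gamma} includes a window of length $s$ that ends at a mode of $\Bin(t,p)$. Let $\sigma^2=tp(1-p)$. This window has probability $(1+o(1))s/(\sigma\sqrt{2\pi})$ if $\sigma/s\to\infty$, and $\Omega(1)$ if $\sigma=O(s)$. Also $\max_jg(j,1/2)=(1+o(1))s\beta_0$. This proves the first claim. It also shows that any $p$ that minimizes $\max_jg(j,p)$ is $1/2+o(1)$.

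For $d\le s$ we have
\begin{equation}\label{eq:T}
T(p)-tp=(d+\min\{r,s-r\})/2+O(s|p-1/2|).
\end{equation}
For (i), choose $p=1/2+O(1/t)$ such that $j=T(p)$ is an integer. By \eqref{eq:T}, $u:=u(j,p)=(e+1)/2+o(1)$, so $\Gamma\le g(j,p)$ by Fact~\ref{fact:bin}(c). Let $G(x)=g((t+s+1)/2-x,1/2)$. By \eqref{eq:move}, $g(j,p)=(1+o(1/t))G(u)$. The function $G$ is even, and Fact~\ref{fact:bin}(b) gives $G(x)=(1-(2+o(1))x^2/t)G(0)$ for $x=o(\sqrt t)$. As $\max_ig(i,1/2)\ge G(1/2)$, we obtain
\[
\Gamma\le\Big(1-(1+o(1))\frac{e(e+2)}{2t}\Big)\max_ig(i,1/2).
\]

For (ii), let $p$ minimize $\max_ig(i,p)$, and let $j=\lceil T(p)\rceil$. By \eqref{eq:T}, $u(j,p)\ge s/12-1/2-o(s)\ge1$. So $\Gamma\le g(j,p)<g(j+1,p)$ by Fact~\ref{fact:bin}(c).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFHRRS} N. Alon, P. Frankl, H. Huang, V. R\"odl, A. Ruci\'nski, and B. Sudakov, \emph{Large matchings in uniform hypergraphs and the conjectures of Erd\H{o}s and Samuels}, J. Combin. Theory Ser. A \textbf{119} (2012), 1200--1215.
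\bibitem{DH} D. E. Daykin and R. H\"aggkvist, \emph{Degrees giving independent edges in a hypergraph}, Bull. Austral. Math. Soc. \textbf{23} (1981), 103--109.
\bibitem{Dirac} G. A. Dirac, \emph{Some theorems on abstract graphs}, Proc. London Math. Soc. (3) \textbf{2} (1952), 69--81.
\bibitem{Erdos} P. Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964), 183--190.
\bibitem{ES} P. Erd\H{o}s and M. Simonovits, \emph{Supersaturated graphs and hypergraphs}, Combinatorica \textbf{3} (1983), 181--192.
\bibitem{Feige} U. Feige, \emph{On sums of independent random variables with unbounded variance and estimating the average degree in a graph}, SIAM J. Comput. \textbf{35} (2006), 964--984.
\bibitem{HSW} J. Han, L. Sun, and G. Wang, \emph{Minimum degree conditions for Hamilton $\ell$-cycles in $k$-uniform hypergraphs}, arXiv:2503.05275.
\bibitem{HZ} J. Han and Y. Zhao, \emph{Forbidding Hamilton cycles in uniform hypergraphs}, J. Combin. Theory Ser. A \textbf{143} (2016), 107--115.
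\bibitem{Harper} L. H. Harper, \emph{On an isoperimetric problem for Hamming graphs}, Discrete Appl. Math. \textbf{95} (1999), 285--309.
\bibitem{IHV} P. Ivanisvili, R. van Handel, and A. Volberg, \emph{Rademacher type and Enflo type coincide}, Ann. of Math. (2) \textbf{192} (2020), 665--678.
\bibitem{KK} G. Y. Katona and H. A. Kierstead, \emph{Hamiltonian chains in hypergraphs}, J. Graph Theory \textbf{30} (1999), 205--212.
\bibitem{KMO} D. K\"uhn, R. Mycroft, and D. Osthus, \emph{Hamilton $\ell$-cycles in uniform hypergraphs}, J. Combin. Theory Ser. A \textbf{117} (2010), 910--927.
\bibitem{LS} R. Lang and N. Sanhueza-Matamala, \emph{Minimum degree conditions for tight Hamilton cycles}, J. Lond. Math. Soc. (2) \textbf{105} (2022), 2249--2323.
\bibitem{LSloose} R. Lang and N. Sanhueza-Matamala, \emph{Loose Hamiltonicity}, arXiv:2512.08837.
\bibitem{LSV} R. Lang, M. Schacht, and J. Volec, \emph{Tight Hamiltonicity from dense links of triples}, arXiv:2403.14518.
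\bibitem{LWZZ} H. Lin, G. Wang, J. Zhang, and W. Zhou, \emph{Large tight components and Dirac thresholds for tight Hamilton cycles}, arXiv:2610.38560.
\bibitem{PRRS} J. Polcyn, C. Reiher, V. R\"odl, and B. Sch\"ulke, \emph{On Hamiltonian cycles in hypergraphs with dense link graphs}, J. Combin. Theory Ser. B \textbf{150} (2021), 17--75.
\bibitem{RRRSS} C. Reiher, V. R\"odl, A. Ruci\'nski, M. Schacht, and E. Szemer\'edi, \emph{Minimum vertex degree condition for tight Hamiltonian cycles in $3$-uniform hypergraphs}, Proc. Lond. Math. Soc. (3) \textbf{119} (2019), 409--439.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, \emph{An approximate Dirac-type theorem for $k$-uniform hypergraphs}, Combinatorica \textbf{28} (2008), 229--260.
\bibitem{Usp} J. V. Uspensky, \emph{Introduction to mathematical probability}, McGraw-Hill, New York, 1937.
\end{thebibliography}
\end{document}
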